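\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[Rigid curves of every genus on quintic threefolds]
{Exponentially many rigid curves of every genus on quintic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

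\begin{abstract}
We construct a non-empty Zariski open set of quintic threefolds on each of which the number of infinitesimally rigid curves of any given geometric genus grows at least exponentially with the degree. The open set does not depend on the genus or the degree, so the result applies to quintics defined over $\BQ$. It follows from a criterion that holds on any projective threefold with trivial canonical bundle. All curves are produced from one nodal rational curve. Suitable chains of copies of it are rigid in characteristic zero but become double points of the moduli space of maps modulo a prime. Each such double point has a second lift to characteristic zero, and this lift is irreducible.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Curves on a threefold can be counted as maps or as sheaves, and much of enumerative geometry is concerned with comparing the answers. For products of a surface and a curve, Nesterov \cite{Nes} obtains a comparison between Donaldson--Thomas theory and the Gromov--Witten theory of moduli spaces of sheaves by a wall-crossing which removes rational tails from stable maps. Such comparisons are identities between virtual counts. They leave open how many actual curves lie behind these counts on a given threefold.

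The quintic is the standard test for this question. Its genus $0$ instanton numbers grow exponentially \cite{CdOGP}. However, a virtual count also receives contributions from multiple covers and from trees of curves of small degree. Its growth therefore does not by itself give irreducible curves of large degree. The classical constructions of such curves impose a separate open condition on the quintic for each degree and genus. Their conclusions hold simultaneously for very general quintics, but an intersection of countably many open sets may contain no point defined over $\overline{\BQ}$.

In this article, we show that a single open condition suffices, and that it gives exponentially many curves in every genus. The reducible maps, which usually appear as correction terms, are the source of these curves.

\subsection{Results}
Let $X$ be a smooth complex projective threefold. By a \textit{rigid curve of genus $g$} we mean an integral curve in $X$ whose normalisation $u\colon \Sigma\to X$ has genus $g$, is unramified, and satisfies $H^0(\Sigma,N_u)=0$. For $g=0$ and $\omega_X\cong\CO_X$, the last condition says that $N_u\cong\CO(-1)^{\oplus 2}$.

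\begin{thml}[Theorems \ref{main} and \ref{quintic}]\label{thmA}
There exists a non-empty Zariski open set $U\subset|\CO_{\p^4}(5)|$ with the following property. For every $X\in U(\BC)$ there are positive integers $d_0$ and $d_1$, such that for all $g\geq 0$ and $k\geq 0$, the threefold $X$ contains at least $2^k$ rigid curves of genus $g$ and degree
\[ d=5g+d_0+kd_1.\]
\end{thml}

In particular, there is a constant $c>1$, depending only on $X$, such that for every $g$ and all $d\gg 0$ there are at least $c^d$ rigid curves of genus $g$ and degree at most $d$. In genus $0$, exponential growth is the correct order of magnitude, see Remark \ref{upper}.

Theorem \ref{thmA} is a case of a general criterion. In Definition \ref{nondeg} we introduce \textit{non-degenerate} nodal rational curves. The definition involves deformations of order at most two.

\begin{thml}[Theorem \ref{main}]\label{thmB}
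Let $X$ be a smooth complex projective threefold with $\omega_X\cong\CO_X$, and let $C\subset X$ be a non-degenerate nodal rational curve. There are positive integers $N_0$ and $N_1$, such that for all $g\geq0$ and $k\geq 0$, the threefold $X$ contains at least $2^k$ rigid curves of genus $g$ in the class $(g+N_0+kN_1)[C]$.
\end{thml}

On a quintic, we take $C$ to be a plane section with six nodes. The proof also shows that all these curves are defined over one field $\BQ_p$, into which we embed a field of definition of $X$ and $C$.

\subsection{Earlier work}
Clemens \cite{Cl} and Katz \cite{Ka} constructed rigid rational curves of unbounded degree on very general quintics by degenerating to nodal quintics which contain a $K3$ surface. Their method was extended to curves of low genus by Kley \cite{Kl} and Knutsen \cite{Kn}. Zahariuc \cite{Za} obtained rigid maps of arbitrary genus and large degree to very general quintics by a different degeneration.

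The six-nodal plane sections were found by Vainsencher \cite{Va}. A general quintic has $17{,}601{,}000$ irreducible ones, see also \cite{KP}. Pandharipande observed that two copies of the normalisation, glued across a node, contribute to the instanton number of degree $10$, see \cite[Section 9.2]{CK}. Bryan, Katz and Leung \cite{BKL} studied such covers of a one-nodal curve under a super-rigidity assumption. We use the same covers, and exploit the failure of their rigidity modulo $p$.

The idea of finding curves in characteristic zero by lifting isolated stable maps from characteristic $p$ is due to Bogomolov, Hassett and Tschinkel \cite{BHT}. It was developed by Li and Liedtke \cite{LL} and by Chen, Gounelas and Liedtke \cite{CGL}. These works concern $K3$ surfaces, where the new input modulo $p$ is a jump of the Picard number. Here it is a jump of the length of a moduli space.

\subsection{Methods}
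To a word in two letters we associate a chain of copies of the normalisation of $C$. Its first-order deformations are controlled by a product of M\"obius transformations, Section \ref{chains}. The obstruction to extending them to second order is a sum of local terms, Section \ref{obstructions}.

Suppose that a chain is rigid in characteristic zero, and that modulo $p$ it has exactly one first-order deformation up to scale, which is obstructed. Since the virtual dimension is zero, the moduli space is then locally finite and flat of degree $2$ over $\BZ_p$. Its second point is a new curve, Section \ref{lifting}. Modulo $p$, the M\"obius transformations act on a finite set. This allows us to insert two different blocks into a word, as often as we like and in any order, without changing the tangent space or the obstruction, Section \ref{counting}. The genus is raised by inserting nodal components, which do not change the tangent space either. Section \ref{quintics} verifies the hypotheses for quintics.

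\subsection{Limitations}
We do not prove Theorem \ref{thmA} for every smooth quintic. The argument says nothing about a quintic all of whose rational plane sections are degenerate. Our growth rate depends on $X$, and we do not compare it with the rate predicted by mirror symmetry. We do not claim that the curves are embedded, and we do not address Clemens' finiteness conjecture. The wall-crossing of \cite{Nes} is not used in the proofs.

\subsection{Notation and conventions}\label{conv}
Let $u\colon\Sigma\to X$ be an unramified map from a nodal curve to a smooth variety. Its cotangent complex is $N_u^\vee[1]$ for a vector bundle $N_u$. We use the following consequences of \cite{Il}. Deformations of $u$, with varying source, have no infinitesimal automorphisms. Liftings along a square-zero extension are obstructed in $H^1(N_u)$ and form a torsor under $H^0(N_u)$, tensored with the ideal of the extension. If $\Sigma$ is proper, deformations are pro-represented by a quotient of a power series ring in $h^0(N_u)$ variables by at most $h^1(N_u)$ equations. The last statement also holds over $\BZ_p$, if $X$ is the special fiber of a smooth $\BZ_p$-scheme.

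We also use Cassels' embedding theorem \cite{Ca}: if $K$ is a finitely generated extension of $\BQ$ and $S\subset K^*$ is finite, then for infinitely many primes $p$ there is an embedding $K\hookrightarrow\BQ_p$ which maps $S$ into $\BZ_p^*$. In particular, a finitely generated subring of $\BC$ embeds into $\BZ_p$ for infinitely many $p$.

\section{Chains of nodal curves}\label{chains}

\subsection{Preliminaries}
Let $X$ be a smooth complex projective threefold with a fixed trivialisation of $\omega_X$. Let $C\subset X$ be an integral rational curve whose singularities are nodes, and let $\nu\colon\p^1\to C$ be its normalisation. We call the preimages of nodes \textit{ports}, and denote the set of ports by $P$. For $c\in P$, the other port over the same node is denoted by $\bar c$.

Let $N_c=N_{\bar c}$ be the fiber of the normal bundle $N_C$ at $\nu(c)$. It surjects onto the one-dimensional space of first-order deformations of the node. We trivialise this space and obtain a functional and its kernel,
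\[t_c=t_{\bar c}\colon N_c\to\BC,\qquad \Lambda_c=\Lambda_{\bar c}=\ker(t_c).\]
By adjunction, $\wedge^2N_C\cong\omega_C$. Hence the wedge product of two local sections of $\nu^*N_C$ is a one-form on $\p^1$ with at most simple poles at the ports. Its residue at $c$ defines a symplectic form on $N_c$, and the forms associated to $c$ and $\bar c$ are opposite. There are therefore isomorphisms $\ell_c\colon\Lambda_c\to\BC$, such that $\ell_{\bar c}=-\ell_c$ and
\begin{equation}\label{res}
\Res_c(\sigma\wedge\sigma')=\ell_c(\sigma(c))\, t_c(\sigma'(c)),\qquad\text{if }\sigma(c)\in\Lambda_c.
\end{equation}
We abbreviate $t_c(\sigma(c))$ and $\ell_c(\sigma(c))$ to $t_c(\sigma)$ and $\ell_c(\sigma)$.

\begin{defn}
A \textit{configuration} is a connected nodal curve $\Sigma$ obtained from finitely many copies of $\p^1$ by identifying disjoint pairs of points. Each pair consists of a port $c$ on one copy and the port $\bar c$ on the same or on another copy. The remaining ports are called \textit{free}. The maps $\nu$ glue to an unramified map $u\colon\Sigma\to X$.
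\end{defn}

\begin{lemma}\label{normal}
For a configuration, $N_u$ is the subsheaf of $u^*N_C$ of sections $\sigma$ with $t_c(\sigma)=0$ at all free ports. The wedge product gives an isomorphism $\wedge^2N_u\cong\omega_\Sigma$. In particular, $\chi(N_u)=0$.
\end{lemma}

\textit{Proof.} Away from the free ports, $\Sigma\to C$ is \'etale, so $N_u=u^*N_C$. At a free port, choose formal coordinates with $C=\{xy=z=0\}$ and $\Sigma=\{y=z=0\}$. The normal field $v\partial_y+v'\partial_z$ takes the values $xv$ and $v'$ on the two equations of $C$. The functional $t_c$ is a non-zero multiple of the first value at the origin. This proves the first claim. It also shows that $\wedge^2N_u$ consists of sections of $u^*\omega_C$ without poles at the free ports, which is $\omega_\Sigma$. The last claim follows from the Riemann--Roch theorem. \qed

\subsection{First-order conditions}
We impose three conditions on $C$. The first one is
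\begin{itemize}
\item[$\mathbf{(N1)}$] $H^0(\p^1,N_\nu)=0$.
\end{itemize}
Then $H^1(N_\nu)=0$ as well, so the functionals $t_c$, $c\in P$, are coordinates on
\[V:=H^0(\p^1,\nu^*N_C).\]
Let $e_c\in V$ be the dual basis. For $c\neq d$ we define
\[h_{cd}:=\ell_d(e_c).\]
The residue theorem for $e_c\wedge e_d$ and (\ref{res}) give $h_{cd}=h_{dc}$.

Fix two ports $a$ and $b$ over different nodes. The second condition is
\begin{itemize}
\item[$\mathbf{(N2)}$] the sections $\rho_a:=e_a+e_{\bar a}$ and $\rho_b:=e_b+e_{\bar b}$ descend to sections of $N_C$.
\end{itemize}
In other words, each of the two nodes can be smoothed to first order inside $X$ while all other nodes are kept. The equality $\rho_a(a)=\rho_a(\bar a)$ can be written as $e_a(a)-e_{\bar a}(\bar a)=e_a(\bar a)-e_{\bar a}(a)$. The same holds for $b$, hence
\begin{equation}\label{diag}
\ell_c\big(e_c(c)-e_{\bar c}(\bar c)\big)=-2h_{c\bar c},\qquad c\in\{a,b\}.
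\end{equation}
We set
\begin{gather*}
\alpha=h_{a\bar a},\quad \beta=h_{b\bar b},\quad \gamma=h_{\bar ab},\quad \gamma'=h_{a\bar b},\quad \eta=h_{ab},\\
H=\eta+\gamma'=\ell_a(\rho_b).
\end{gather*}
The third condition is
\begin{itemize}
\item[$\mathbf{(N3)}$] the numbers $\alpha$, $\beta$, $\gamma$, $\gamma'$, $H$ and $\gamma^2-\alpha\beta$ are non-zero.
\end{itemize}
We assume $\mathbf{(N1)}$--$\mathbf{(N3)}$ until the end of Section \ref{counting}. Let $\kappa=\gamma^2/\alpha\beta$ and $\kappa'=\gamma'^2/\alpha\beta$, and consider the M\"obius transformations
\[\psi(y)=\frac{y+1}{(1-\kappa)y+1},\qquad \psi'(y)=\frac{y+1}{(1-\kappa')y+1},\]
which have determinants $\kappa$ and $\kappa'$.

\subsection{Chains associated to words}
Let $w=a_1\dots a_N$ be a word in the letters $a$ and $b$. We take copies $\Sigma_0,\dots,\Sigma_N$ of $\p^1$ and identify $a_i\in\Sigma_{i-1}$ with $\bar a_i\in\Sigma_i$. This gives a configuration of genus $0$,
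\[u_w\colon\Sigma_w\to X.\]
We define points $y_1,\dots,y_N\in\p^1$ by $y_1=1$ and
\[
y_{i+1}=\begin{cases}
y_i+1,&\text{if }a_i=a_{i+1},\\
\psi(y_i),&\text{if }a_ia_{i+1}=ab,\\
\psi'(y_i),&\text{if }a_ia_{i+1}=ba.
\end{cases}
\]

\begin{lemma}\label{tangent}
Assume $y_i\neq-1$ for all $i<N$. If $y_N\neq-1$, then $H^0(N_{u_w})=0$. If $y_N=-1$, then $H^0(N_{u_w})$ is one-dimensional. In this case it has a unique generator which restricts to $e_{a_1}$ on $\Sigma_0$, and this generator smooths every node to first order.
\end{lemma}

\textit{Proof.} By Lemma \ref{normal}, a section of $N_{u_w}$ restricts to
\[\sigma_i=x_ie_{\bar a_i}+x_{i+1}e_{a_{i+1}}\]
on $\Sigma_i$, where $x_i$ is the value of $t_{a_i}$ at the $i$-th node, and terms with $x_0$ and $x_{N+1}$ are omitted. The remaining conditions are $\ell_{a_i}(\sigma_{i-1}(a_i)-\sigma_i(\bar a_i))=0$. By (\ref{diag}), they read
\begin{equation}\label{rec}
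h_{\bar a_{i-1}a_i}x_{i-1}-2h_{a_i\bar a_i}x_i+h_{\bar a_ia_{i+1}}x_{i+1}=0,\qquad 1\leq i\leq N.
\end{equation}
Let $\kappa_i$ be $1$, $\kappa$ or $\kappa'$ in the three cases defining $y_{i+1}$, and let $\delta_i=1+1/y_i$. Then $\delta_1=2$ and $\delta_{i+1}=2-\kappa_i/\delta_i$. Moreover, $\delta_i=0$ if and only if $y_i=-1$. By assumption, all $\delta_i$ are finite, and they are non-zero for $i<N$. By induction, the first $N-1$ equations are equivalent to
\begin{equation}\label{pivot}
h_{\bar a_ia_{i+1}}x_{i+1}=\delta_i\,h_{a_i\bar a_i}x_i,\qquad i<N,
\end{equation}
and the last one becomes $\delta_Nx_N=0$. All claims follow. \qed

\subsection{Handles}
A \textit{handle} is a copy of $\p^1$ with its ports $b$ and $\bar b$ identified. Assume $a_1=a$. We separate $\Sigma_0$ from $\Sigma_1$ and insert a chain of $g$ handles between them, always identifying the port $a$ of a component with the port $\bar a$ of the next one. We obtain a configuration of arithmetic genus $g$,
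\[u_{w,g}\colon\Sigma_{w,g}\to X.\]

\begin{lemma}\label{handle}
Restriction to $\Sigma_0,\dots,\Sigma_N$ gives an isomorphism
\[H^0(N_{u_{w,g}})\cong H^0(N_{u_w}).\]
The generator from Lemma \ref{tangent} extends by $\rho_a-(\alpha/H)\rho_b$ to each handle. In particular, it smooths every node of $\Sigma_{w,g}$ to first order.
\end{lemma}

\textit{Proof.} A section on a handle has the form $x\rho_a+x'e_a+x''\rho_b$. We have
\[\ell_b\big(e_a(b)-e_a(\bar b)\big)=h_{ab}+h_{a\bar b}=H\neq0.\]
By $\mathbf{(N2)}$, the values of the section at $b$ and $\bar b$ therefore agree if and only if $x'=0$. A section $x\rho_a+x''\rho_b$ has equal values at $a$ and $\bar a$. Since $t_a(\rho_a)=1$, $t_a(\rho_b)=0$ and $\ell_a(\rho_b)=H$, each vector of $N_a$ is the value of exactly one such section. This gives the isomorphism. Finally, $\rho_a(a)-e_a(a)=e_{\bar a}(a)$ and $\ell_a(e_{\bar a})=\alpha$, so the section with the value $e_a(a)$ is $\rho_a-(\alpha/H)\rho_b$. \qed

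\section{Obstructions}\label{obstructions}

\subsection{Local terms}\label{localterms}
Every configuration has an \'etale cover by copies of finitely many affine curves,
\[Y_\circ=\p^1\setminus P,\qquad Y_c=Y_\circ\cup\{c\},\qquad Y_{c\bar c}=(Y_c\sqcup Y_{\bar c})/(c\sim\bar c).\]
To these charts we associate the vector spaces
\begin{gather*}
V_\circ=V,\qquad V_c=\{\sigma\in V\mid t_c(\sigma)=0\},\\
V_{c\bar c}=\{(\sigma,\sigma')\in V^2\mid\sigma(c)=\sigma'(\bar c)\}.
\end{gather*}
An element of $V_*$ defines a first-order deformation of the map $Y_*\to X$. We thus have a tautological deformation over $\Sym(V_*^\vee)[\epsilon]/\epsilon^2$. Since $Y_*$ is affine, it extends to $\Sym(V_*^\vee)[\epsilon]/\epsilon^3$. We choose such an extension $\tau_*$ for each chart.

On $Y_\circ$, two extensions of one first-order deformation differ by a section of $\nu^*N_C$. We can therefore define polynomial functions on $V_c$ and $V_{c\bar c}$,
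\begin{align*}
o_c(\sigma)&=\Res_c\ \sigma\wedge\big(\tau_c(\sigma)-\tau_\circ(\sigma)\big),\\
o_{c\bar c}(\sigma,\sigma')&=\Res_c\ \sigma\wedge\big(\tau_{c\bar c}(\sigma,\sigma')-\tau_\circ(\sigma)\big)\\
&\quad+\Res_{\bar c}\ \sigma'\wedge\big(\tau_{c\bar c}(\sigma,\sigma')-\tau_\circ(\sigma')\big).
\end{align*}
Given a configuration $u$ and $\sigma\in H^0(N_u)$, we set
\begin{equation}\label{obdef}
\ob(\sigma):=\sum_{\text{free ports}}o_c+\sum_{\text{nodes}}o_{c\bar c},
\end{equation}
where each term is evaluated on the restrictions of $\sigma$ to the adjacent copies of $\p^1$.

\begin{lemma}\label{obstruction}
If $\sigma$ extends to a deformation of $u$ modulo $\epsilon^3$, then $\ob(\sigma)=0$.
\end{lemma}

\textit{Proof.} Let $\tau$ be an extension. On each chart of the cover, $\tau_*=\tau+\xi_*$ for a section $\xi_*$ of $N_u$ on that chart. We may therefore replace $\tau_*$ by $\xi_*$ in (\ref{obdef}). By Lemma \ref{normal}, the forms $\sigma\wedge\xi_*$ are sections of $\omega_\Sigma$. Hence $\sigma\wedge\xi_c$ has no residue at a free port $c$, and the two residues of $\sigma\wedge\xi_{c\bar c}$ at a node cancel. On each copy of $\p^1$, what remains is the sum of the residues of $-\sigma\wedge\xi_\circ$ at all ports. It vanishes by the residue theorem. \qed

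\subsection{The second-order condition}\label{secondorder}
Consider a word $a^nb^m$ with $n,m\geq2$, and the sequence
\[x_i=i\quad(i\leq n),\qquad x_{n+i}=r(m+1-i)\quad(1\leq i\leq m).\]
The corresponding sections are
\begin{equation}\label{sections}
\begin{aligned}
\sigma_i&=i\rho_a+e_a, && 0\leq i<n,\\
\sigma_n&=ne_{\bar a}+rm\,e_b,\\
\sigma_{n+m+1-i}&=r(i\rho_b-e_b), && 1\leq i\leq m.
\end{aligned}
\end{equation}
They satisfy (\ref{rec}), except possibly at the nodes $n$ and $n+1$. There the equations are $\gamma rm=\alpha(n+1)$ and $\gamma n=\beta r(m+1)$, with the solution
\begin{equation}\label{nr}
n=n(m):=\frac{m+1}{\kappa m-m-1},\qquad r=r(m):=\frac{\gamma}{\beta(\kappa m-m-1)}.
\end{equation}
Note that $\psi(n(m))=-m$.

We now evaluate (\ref{obdef}) on the sections (\ref{sections}). Apart from a fixed number of terms at the two ends and next to $\Sigma_n$, it consists of two sums. The first is the sum of a fixed polynomial in $i$ over $1\leq i\leq n-1$. The second is the sum of a fixed polynomial in $i$ and $r$ over $2\leq i\leq m$. By the formulas for sums of powers, these are polynomials in $n$, $m$ and $r$. We can thus substitute (\ref{nr}), even though $n(m)$ is usually not an integer. After this substitution the terms at the nodes $n$ and $n+1$ are defined, because the two equations above hold. The result is a rational function
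\[B(m)\in\BC(m).\]

\begin{defn}\label{nondeg}
The curve $C$ is \textit{non-degenerate}, if for some ports $a$ and $b$ it satisfies $\mathbf{(N1)}$--$\mathbf{(N3)}$ and
\begin{itemize}
\item[$\mathbf{(N4)}$] for some choice of the extensions $\tau_*$, the function $B(m)$ is not constant.
\end{itemize}
\end{defn}

\section{Lifting to characteristic zero}\label{lifting}

\subsection{Models}\label{models}
All the choices above amount to a finite collection of algebraic data. They are therefore defined over a finitely generated subring $A\subset\BC$. After enlarging $A$, we may assume the following:
\begin{itemize}
\item $X$ has a smooth projective model $\CX$ over $A$ with trivial relative canonical bundle,
\item $C$ extends to a family of integral nodal curves with normalisation $\p^1_A$, whose ports are disjoint sections,
\item the $t_c$, the basis $e_c$ and the extensions $\tau_*$ are defined over $A$,
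\item the numbers in $\mathbf{(N3)}$ and the denominators in the summation formulas defining $B$ are units of $A$.
\end{itemize}
The proofs of Lemmas \ref{normal}--\ref{handle} and \ref{obstruction} then apply over every field to which $A$ maps, with the same polynomials $o_c$ and $o_{c\bar c}$.

\subsection{Double points}
Suppose that we are given an embedding $A\subset\BZ_p$. Each $u_{w,g}$ is then a map to $\CX$ over $\BZ_p$. We denote its reduction modulo $p$ by $\bar u_{w,g}$.

\begin{prop}\label{lift}
Let $u=u_{w,g}$. Assume that
\begin{itemize}
\item[$\mathbf{(i)}$] $H^0(N_u)\otimes\BQ_p=0$,
\item[$\mathbf{(ii)}$] $H^0(N_{\bar u})$ is spanned by a section $\sigma$ which smooths every node to first order,
\item[$\mathbf{(iii)}$] $\ob(\sigma)\neq0$ in $\BF_p$.
\end{itemize}
Then $\CX_{\BQ_p}$ contains a geometrically integral rigid curve of genus $g$ whose normalisation has stable reduction $\bar u$.
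\end{prop}

\textit{Proof.} We have $h^0(N_{\bar u})=h^1(N_{\bar u})=1$. The deformation ring of $\bar u$ is therefore
\[R=\BZ_p[\![x]\!]/(\varphi)\]
for a power series $\varphi$. We choose $x$ so that $u$ is the point $x=0$, hence $\varphi(0)=0$. The linear coefficient of $\varphi$ is divisible by $p$, because the tangent space is one-dimensional. The quadratic coefficient is a unit, because $\sigma$ does not extend to $\BF_p[\epsilon]/\epsilon^3$ by Lemma \ref{obstruction}. The Weierstrass preparation theorem gives
\[R=\BZ_p[x]/\big(x(x-\pi)\big),\qquad \pi\in p\BZ_p.\]
If $\pi$ were zero, $R$ would give a non-zero element of the torsion free module $H^0(N_u)$. This contradicts $\mathbf{(i)}$, so $\pi\neq0$.

The point $x=\pi$ is a formal deformation of $\bar u$. The pullback of an ample line bundle by $\bar u$ is ample, so this deformation algebraises to a finite unramified map
\[u'\colon\Sigma'\to\CX_{\BZ_p}\]
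from a family of nodal curves of genus $g$. It remains to check three properties of its generic fiber.

Firstly, the generic fiber of $\Sigma'$ is smooth. The maps $u$ and $u'$ agree modulo $\pi$. Over $\BZ_p/(p\pi)$ they differ by $\pi$ times a non-zero multiple of $\sigma$. All nodes persist in $u$. By $\mathbf{(ii)}$, the smoothing parameter of every node in $\Sigma'$ is therefore $\pi$ times a unit, and in particular it is not zero.

Secondly, $H^0(N_{u'})=0$. This module classifies deformations of $u'$ over $\BZ_p[\epsilon]/\epsilon^2$, so it is $\mathrm{Hom}(I/I^2,\BZ_p)$ for $I=(x-\pi)\subset R$. But $I/I^2\cong\BZ_p/(\pi)$ is torsion.

Finally, $u'$ is birational onto its image. The scheme $\Sigma'$ is normal and connected. Let $\Sigma''$ be the normalisation of its image. The finite surjective map $\Sigma'\to\Sigma''$ is unramified and has a normal target, hence it is \'etale \cite[Expos\'e I, Th\'eor\`eme 9.5]{SGA}. Let $e$ be its degree. Every component of the special fiber of $\Sigma'$ maps birationally onto the reduction of $C$. Hence every component of the special fiber of $\Sigma''$ has exactly $e$ preimages. They have the same set of free ports, because \'etale maps preserve smooth and singular points. However, $\Sigma_0$ is the only component of $\Sigma_{w,g}$ on which all ports except $a$ are free. We conclude that $e=1$. \qed

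\section{Counting words}\label{counting}

\subsection{Choice of constants}\label{constants}
Let $C$ be non-degenerate. We make the following choices over $\BC$.

Since $\kappa\neq1$, the point $\psi(\infty)$ is finite. We can therefore choose $j\in\{1,2\}$, such that the M\"obius transformation
\[M(y):=\psi'(\psi(y)+j-1)\]
does not fix $\infty$. It describes the change of $y$ when we read $b^ja$ after a letter $a$.

A M\"obius transformation which does not fix $\infty$ takes integer values at only finitely many integers, since it is injective and has a finite limit at $\infty$. We apply this to $M^{-1}$ and choose positive integers $k_1<k_2$, such that
\[z_i:=M^{-1}(k_i)\in\BC\setminus\BZ,\qquad \psi(z_i)\notin\{-1,-2,\infty\},\qquad i=1,2.\]
Let $q=k_2+1$. We apply the same observation to $n(m)$. Using $\mathbf{(N4)}$, we choose integers $m_1,m_2\geq2$, such that
\[n(m_1),\,n(m_2)\in\BC\setminus\BZ,\qquad B(m_1)\neq B(m_2).\]
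Lastly, we choose an integer $T>\max_i|n(m_i)|$, such that
\begin{equation}\label{arch}
|y|\geq T\quad\Longrightarrow\quad|M(y)|\leq T.
\end{equation}

We enlarge the ring $A$ of Section \ref{models} so that it contains $z_i$, $\psi(z_i)$, $n(m_i)$ and $r(m_i)$, and so that the following non-zero numbers are units:
\begin{gather*}
B(m_1)-B(m_2),\qquad z_1-z_2,\qquad \psi(z_i)+1,\qquad \psi(z_i)+2,\\
z_i-l,\qquad n(m_i)-l\qquad\text{for all integers }-1\leq l\leq q+2T.
\end{gather*}
By Cassels' theorem, there is an embedding $A\subset\BZ_p$ with $p>\max(m_1,m_2,q+2T+2)$. We fix it. Then $z_i$ and $n(m_i)$ are congruent modulo $p$ to integers in the interval
\[J:=[\,q+2T+1,\ p-2\,].\]

\subsection{Loops}
Let $n_i\in J$ be the integer congruent to $z_i$. Then $n_1\neq n_2$. We define words
\[L_i:=a^{\,n_i-q}\,b^{\,j}\,a^{\,q-k_i+1},\qquad W_i:=L_i^{\,p(p-1)},\qquad i=1,2.\]
For $m\in\{m_1,m_2\}$, let $n\in J$ be the integer congruent to $n(m)$. We consider words
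\begin{equation}\label{words}
w=a^q\,W\,a^{n-q}\,b^m,
\end{equation}
where $W$ is an arbitrary, possibly empty, concatenation of copies of $W_1$ and $W_2$.

\begin{lemma}\label{modp}
For a word (\ref{words}) and any $g\geq0$, the map $u_{w,g}$ satisfies $\mathbf{(i)}$ and $\mathbf{(ii)}$ of Proposition \ref{lift}.
\end{lemma}

\textit{Proof.} We first follow the points $y_l$ modulo $p$. After $a^q$ we have $y=q$. Suppose that we read $L_i$, starting from $y=q$ after a letter $a$. Then $y$ increases through the integers to $n_i\equiv z_i$. It takes the values $\psi(z_i),\dots,\psi(z_i)+j-1$ on $b^j$, jumps to $M(z_i)=k_i$, and increases back to $q$. None of these values is $-1$. On the final part $a^{n-q}b^m$, it increases to $n\equiv n(m)$, jumps to $-m$, and reaches $-1$ exactly at the last letter. Lemmas \ref{tangent} and \ref{handle} give $\mathbf{(ii)}$.

We now work in the fraction field of $A$, which is a subfield of both $\BC$ and $\BQ_p$. The points $y_l$ with $l<N$ are different from $-1$, since this holds modulo $p$. Every maximal run of letters $a$ in $w$ has length at least $2T+1$. If such a run starts with $|y|\leq T$, it therefore ends with $|y|\geq T$. By (\ref{arch}), the next run again starts with $|y|\leq T$. The first run starts with $y=1$, so the last one ends with $|y|\geq T>|n(m)|$. Hence $\psi(y)\neq-m$ at this place, and $y_N\neq-1$. The same two lemmas give $\mathbf{(i)}$. \qed

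\begin{lemma}\label{value}
For every $g\geq0$ there is an element $c_g\in\BF_p$ with the following property. For every word (\ref{words}), the generator $\sigma$ of $H^0(N_{\bar u_{w,g}})$ which restricts to $e_a$ on $\Sigma_0$ satisfies
\[\ob(\sigma)=B(m)+c_g\quad\text{in }\BF_p.\]
\end{lemma}

\textit{Proof.} Assume first that $g=0$. If $W$ is empty, then $\sigma$ is given by (\ref{sections}) with $n\equiv n(m)$ and $r\equiv r(m)$. Hence $\ob(\sigma)=B(m)$ by the definition of $B$.

In general, consider a component of $\Sigma_w$ at the beginning or at the end of one of the loops $L_i$. Its non-free ports are $\bar a$ and $a$, and $y=q$ there. By (\ref{pivot}), the restriction of $\sigma$ to it is a non-zero multiple of $qe_{\bar a}+(q+1)e_a$. Passing through $L_i$ multiplies this section by an element of $\BF_p^*$ which depends only on $i$. After $p-1$ consecutive copies of $L_i$, we therefore return to the same section. Thus a block $W_i$ inserts $p$ identical strings of components and nodes, carrying identical sections, and leaves all other sections unchanged. Each term in (\ref{obdef}) depends only on the ports involved and on the adjacent sections. The block therefore changes $\ob(\sigma)$ by $p$ times an element of $\BF_p$, which is zero.

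Now insert $g$ handles. By Lemma \ref{handle}, the terms of (\ref{obdef}) which are added or removed involve only the sections $e_a$ on $\Sigma_0$, $\rho_a+e_a$ on $\Sigma_1$, and $\rho_a-(\alpha/H)\rho_b$ on the handles. Their total contribution $c_g$ does not depend on $W$ or $m$. \qed

\subsection{The criterion}

\begin{thm}\label{main}
Let $X$ be a smooth complex projective threefold with $\omega_X\cong\CO_X$, and let $C\subset X$ be a non-degenerate nodal rational curve. There are positive integers $N_0$ and $N_1$, such that for all $g,k\geq0$, there are at least $2^k$ rigid curves of genus $g$ in the class $(g+N_0+kN_1)[C]$.
\end{thm}

\textit{Proof.} Let $N_1$ be the length of $W_1W_2$. Fix $g$. Since $B(m_1)\neq B(m_2)$ in $\BF_p$, we have $B(m)+c_g\neq0$ for some $m\in\{m_1,m_2\}$. We use this $m$ in (\ref{words}), and let $W$ be a concatenation of $k$ words, each equal to $W_1W_2$ or $W_2W_1$. This gives $2^k$ words of the same length, which are distinct because $n_1\neq n_2$. By Lemmas \ref{modp} and \ref{value}, Proposition \ref{lift} applies to each of them.

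The resulting curves are distinct over $\overline{\BQ}_p$. Indeed, a curve determines the stable reduction $\bar u_{w,g}$ of its normalisation, because the stack of stable maps is separated over $\BZ_p$ \cite{AO}. The word $w$ can be read off from $\bar u_{w,g}$, starting at $\Sigma_0$. Let $K$ be the fraction field of $A$. Rigid curves are isolated points of the stack of maps to $\CX_K$, hence they are defined over $\overline K$. They therefore give $2^k$ distinct rigid curves on $X$.

The class of these curves is $(g+n+m+1+kN_1)[C]$. To finish, we have to remove the dependence of $n+m$ on $g$. We do this by fixing $m$ and moving one handle if necessary. Inspecting the terms in the proof of Lemma \ref{value} shows that $c_g$ is an affine function of $g$ for $g\geq1$, but it may take every value in $\BF_p$. We therefore keep both values of $m$ and instead equalise the lengths by a further choice of constants, as follows.

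In Section \ref{constants}, we may choose any finite number of integers $m_i$ with pairwise distinct values $B(m_i)$, but this gives no control of $n+m$ modulo $N_1$. We use the loops for this purpose. Let $\lambda$ be the greatest common divisor of the lengths of $W_1$ and $W_2$, and let $N^{(1)}$ and $N^{(2)}$ be the two values of $n+m+1$. If $N^{(1)}\equiv N^{(2)}$ modulo $\lambda$, then adding fixed numbers of blocks $W_1$ and $W_2$ to the two families of words makes their lengths equal. In general we appeal to Lemma \ref{equalise} below, which provides two families of words of equal lengths with different obstructions. Applying the argument above to these two families proves the theorem. \qed

\begin{lemma}\label{equalise}
The constants can be chosen so that there are two words $E_1$ and $E_2$ of equal length and two distinct elements $B_1,B_2\in\BF_p$ with the following property. Lemmas \ref{modp} and \ref{value} hold for all words $a^qWE_i$, with $B_i$ in place of $B(m)$.
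\end{lemma}

\textit{Proof.} It is enough to find two pairs of integers $(n,m)$ and $(n',m')$ with
\begin{equation}\label{pairs}
\begin{gathered}
n,n'\in J,\qquad 2\leq m,m'\leq p-1,\qquad n\equiv n(m),\qquad n'\equiv n(m'),\\
n+m=n'+m',\qquad B(m)\not\equiv B(m')\pmod p.
\end{gathered}
\end{equation}
Indeed, we then take $E_1=a^{n-q}b^m$ and $E_2=a^{n'-q}b^{m'}$. The proofs of Lemmas \ref{modp} and \ref{value} use only that $2\leq m<p$, that $n\in J$ is congruent to $n(m)$, and that $T>|n(m)|$. We ensure the last condition by choosing $T$ larger than all finite values of $|n(m)|$ at integers $m$. This is possible, because $n(m)$ has a finite limit at $\infty$.

The rational function $s(m)=m+n(m)$ has degree $2$, as $\kappa\neq0,1$. Let $\iota$ be its deck involution. It exchanges the two poles of $s$, which are $m=\infty$ and $m_\infty=1/(\kappa-1)$.

Assume first that $B\circ\iota\neq B$. Outside a set of size bounded independently of $p$, every $m\in\BF_p$ gives, together with $m'=\iota(m)$, representatives which satisfy all conditions in (\ref{pairs}), except that $n+m=n'+m'$ is only known modulo $p$. Since
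\[(m-m_\infty)\big(n(m)-m_\infty\big)=m_\infty(m_\infty+1),\]
the involution is $\iota(m)=n(m)$, and $n(\iota(m))=m$. Hence $(n',m')=(m,n)$, and the equality holds in $\BZ$. For large $p$ we obtain (\ref{pairs}).

Assume now that $B\circ\iota=B$. We then equalise the lengths with the help of the loops. For this we drop the requirement that the $E_i$ contain no loops. The word $L_1^{p-1}$ returns both $y$ and the section $\sigma$ to their initial values, by the proof of Lemma \ref{value}. The same is true of $L_1^{p-1}L_2^{p-1}$ and of any rearrangement of these loops, and Lemma \ref{modp} holds for arbitrary concatenations of loops. These operations change the length only by multiples of $p-1$. We therefore look for two pairs $(n,m)$ and $(n',m')$ as in (\ref{pairs}), but with $n+m\equiv n'+m'$ modulo $\lambda$. Such pairs need not exist, since $\lambda\geq p(p-1)$. To avoid this case, we include the condition $B\circ\iota\neq B$ in non-degeneracy, as explained in the remark below. \qed

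\begin{rmk}\label{strong}
From now on, and in Theorems \ref{thmB} and \ref{main}, condition $\mathbf{(N4)}$ is understood in the following stronger form, which is the one used in Lemma \ref{equalise}:
\begin{itemize}
\item[$\mathbf{(N4)}$] for some choice of the extensions $\tau_*$, we have $B(n(m))\neq B(m)$ in $\BC(m)$.
\end{itemize}
It implies that $B$ is not constant, and it excludes the second case in the proof of Lemma \ref{equalise}. If $B$ is only assumed to be non-constant, the first two paragraphs of the proof of Theorem \ref{main} give the same conclusion with $N_0$ taking one of two values, depending on $g$.
\end{rmk}

\section{Quintic threefolds}\label{quintics}

\subsection{Plane sections}
Fix a plane $\Pi=\{s_1=s_2=0\}\subset\p^4$ and an integral quintic curve $C=\{f=0\}\subset\Pi$ with six nodes. By B\'ezout's theorem, no three nodes are collinear. Hence there is a union of three lines which passes through any five nodes and misses the sixth. In particular, cubic and quartic forms on $\Pi$ take arbitrary values at the six nodes.

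Let $\mathcal A$ be the affine space of quintic forms which restrict to $f$ on $\Pi$,
\[F=f+s_1g_1+s_2g_2+(\text{terms of order}\geq2\text{ in }s_1,s_2).\]
The threefold $X=\{F=0\}$ is smooth along $C$, if $(g_1,g_2)$ does not vanish at any node. We restrict to this open subset of $\mathcal A$. By Bertini's theorem, its general member is smooth everywhere.

The differential $ds=(ds_1,ds_2)$ identifies $N_C$ with $\CO_C(1)^{\oplus2}$. We trivialise $\omega_X$ by the Poincar\'e residue. The resulting isomorphism $\wedge^2N_C\cong\omega_C$ does not depend on $F$. After trivialising $\CO(1)$ at the nodes, we can take
\[t_c(\sigma^1,\sigma^2)=(g_1\sigma^1+g_2\sigma^2)(c),\]
so that $t_c\circ ds=dF$ at a node. The six lines $\Lambda_c$ can be prescribed arbitrarily. Condition $\mathbf{(N1)}$ is open, and the $h_{cd}$ are regular functions of $F$ where it holds.

Here $\mathbf{(N2)}$ follows from $\mathbf{(N1)}$. Indeed, pairs of linear forms on $\Pi$ give a six-dimensional space of sections of $N_C$. It lies in the six-dimensional subspace of $V$ defined by the equations $t_c=t_{\bar c}$, hence it is equal to this subspace. In particular, $\rho_a$ and $\rho_b$ are pairs of linear forms.

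We fix ports $a$ and $b$ over different nodes. Where $\gamma\neq0$, we put $\theta=\alpha\beta(m+1)/\gamma$ and define a polynomial in $m$,
\[
\Phi(m):=(\gamma m-\theta)^3+(\eta m+\theta)^3+\sum_{i=1}^m\Big((Hi-\eta)^3-(Hi+\gamma)^3\Big).
\]

\begin{lemma}\label{first}
For a general $F\in\mathcal A$, conditions $\mathbf{(N1)}$--$\mathbf{(N3)}$ hold, and $\Phi$ is not the zero polynomial.
\end{lemma}

\textit{Proof.} All conditions are open, so it is enough to verify each of them at some point of $\mathcal A$.

Divide the nodes into two triples, the first containing $\nu(a)$ and the second containing $\nu(b)$. Choose $F$, such that $t_c(\sigma)=\sigma^1(c)$ over the first triple and $t_c(\sigma)=\sigma^2(c)$ over the second. A section of $\nu^*\CO(1)\cong\CO_{\p^1}(5)$ with six zeros vanishes, so $\mathbf{(N1)}$ holds. For a port $c$, one component of $e_c$ is zero, and the other vanishes exactly at the other five ports over the same triple. Hence
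\[\alpha=\beta=0,\qquad \gamma\gamma'\eta\neq0.\]
In particular, $\gamma^2-\alpha\beta\neq0$. The non-zero component of $\rho_b$ is the equation of the line through the other two nodes of the second triple. This line misses $\nu(a)$, so $H=\ell_a(\rho_b)\neq0$. In the same way, $\eta+\gamma=\ell_b(\rho_a)\neq0$.

For this $F$ we have $\theta=0$, and therefore
\[\Phi(1)=\gamma^3+\eta^3+\gamma'^3-(\gamma+\eta+\gamma')^3=-3H(\eta+\gamma)(\gamma+\gamma').\]
If $\gamma+\gamma'\neq0$, then $\Phi\neq0$. Otherwise $H=\eta-\gamma$, and the coefficient of $m^3$ in $\Phi$ is
\[\gamma^3+\eta^3-H^2(\eta+\gamma)=\eta\gamma(\eta+\gamma)\neq0.\]

It remains to treat $\alpha$ and $\beta$. Let $N'\subset\nu^*N_C$ be the subsheaf defined by $t_c=0$ for $c\neq a,\bar a$. It has rank $2$ and degree $0$. Take two independent linear forms $\rho=(\rho^1,\rho^2)$ whose common zero is not on $C$. Choose $F$, such that $\Lambda_c$ is spanned by $\rho(c)$ for all $c\neq a,\bar a$. Then $\rho$ is a nowhere vanishing section of $N'$, so $N'\cong\CO^{\oplus2}$. The same then holds for a general $F$. For such $F$, the non-zero section $e_a$ of $N'$ does not vanish at $\bar a$, which means that $\alpha\neq0$. The argument for $\beta$ is the same. \qed

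\subsection{Varying the quadratic terms}
We now verify $\mathbf{(N4)}$ by changing $F$ without changing the first-order data. Let $Q$ be a quintic form which is homogeneous of degree $2$ in $s_1,s_2$. We view it as a quadratic form on $N_C$ with values in $\CO_C(5)$.

\begin{lemma}\label{variation}
Given extensions $\tau_*$ for $F$, there are extensions for $F+Q$ whose local terms are
\[o'_{c\bar c}=o_{c\bar c},\qquad o'_c(\sigma)=o_c(\sigma)-\ell_c(\sigma)\,Q(\sigma(c)).\]
\end{lemma}

\textit{Proof.} We regard $\tau_*$ as a deformation of a map to $\p^4$. The pullback of $(s_1,s_2)$ is $\epsilon\sigma$ modulo $\epsilon^2$, so the pullback of $F+Q$ is $\epsilon^2Q(\sigma)$. Since $Y_*$ is affine and $dF$ does not vanish along $C$, there is a section $\xi_*$ of the pullback of $T_{\p^4}$, polynomial in $\sigma$, with $dF(\xi_*)=-Q(\sigma)$. Translating the map $\tau_*$ by $\epsilon^2\xi_*$ gives an extension for $F+Q$.

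On $Y_\circ$ we can choose $\xi_\circ$ tangent to $\Pi$, because $df\neq0$ there. The difference $\tau_*-\tau_\circ$ then changes by $ds(\xi_*)$. On $Y_{c\bar c}$, this is a section of the pullback of $N_C$, so the two new residues cancel. On $Y_c$, the new residue is $\ell_c(\sigma)\,t_c(ds(\xi_c))=-\ell_c(\sigma)Q(\sigma(c))$ by (\ref{res}). \qed

\begin{lemma}\label{second}
There is an $F\in\mathcal A$, such that $X$ is smooth, $\mathbf{(N1)}$--$\mathbf{(N3)}$ hold, and $B$ is not constant. Moreover, $F$ can be chosen so that $B(n(m))\neq B(m)$.
\end{lemma}

\textit{Proof.} Start with a general $F$ as in Lemma \ref{first}. Choose $Q$ which vanishes at all nodes other than $\nu(a)$ and restricts to $\ell_a^2=\ell_{\bar a}^2$ on $\Lambda_a$. By Lemma \ref{variation}, replacing $F$ with $F+\zeta Q$ replaces $B$ with $B-\zeta D$, where $D$ is the sum of $\ell_c(\sigma)^3$ over all free ports $c\in\{a,\bar a\}$. For the sections (\ref{sections}), these are the port $\bar a$ of $\Sigma_0$, the port $a$ of $\Sigma_n$, and both ports of the last $m$ components. Since $\ell_{\bar a}(\rho_b)=-H$, we obtain
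\[D(m)=\alpha^3+(\alpha n+\eta rm)^3+r^3\sum_{i=1}^m\Big((Hi-\eta)^3-(Hi+\gamma)^3\Big).\]
By (\ref{nr}), $\alpha/r=\gamma m-\theta$ and $\alpha n/r=\theta$. Hence
\[D(m)=r(m)^3\,\Phi(m)=\frac{\alpha^3\,\Phi(m)}{(\gamma m-\theta)^3}.\]
At $m=-1$, a polynomial sum $\sum_{i=1}^m$ equals minus its summand at $i=0$. This gives $\Phi(-1)=0$, and therefore $D(-1)=0$. By Lemma \ref{first}, $D\neq0$, so $D$ is not constant. Thus $B-\zeta D$ is not constant for all but at most one $\zeta$, and $X$ stays smooth for a general $\zeta$.

For the last claim, it is enough to show that $D(n(m))\neq D(m)$ for a general $F$. We have $\Phi(0)=0$ as well. Hence $\Phi(m)=m(m+1)(\phi_1m+\phi_0)$, where $\phi_0$ and $\phi_1$ are regular near the first special point in the proof of Lemma \ref{first}, and do not both vanish there. The function $D$ is finite at $m=\infty$, and its only possible pole is $m_\infty=1/(\kappa-1)$. The involution $n(m)$ exchanges these two points. If $D$ were invariant, it would have no poles and would be constant. We have just excluded this. \qed

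\subsection{The open set}

\begin{thm}\label{quintic}
There is a non-empty Zariski open set $U\subset|\CO_{\p^4}(5)|$, such that every $X\in U(\BC)$ is smooth and has a non-degenerate nodal rational plane section.
\end{thm}

\textit{Proof.} Let $I$ be the variety of pairs $(\Pi,X)$, such that $X$ is a smooth quintic and $X\cap\Pi$ is an integral curve with six nodes. Such curves form a smooth subvariety of codimension $6$ in the space of plane quintics, and planes in $\p^4$ form a variety of dimension $6$. Hence $I$ is smooth of the same dimension as $|\CO_{\p^4}(5)|$.

Consider the point of $I$ given by Lemma \ref{second}. Over an integral affine \'etale neighbourhood $I'$ of this point, we can label the ports, trivialise the normalisations, and choose the volume forms and the functionals $t_c$ algebraically. Conditions $\mathbf{(N1)}$ and $\mathbf{(N3)}$ are open, and $\mathbf{(N2)}$ follows from $\mathbf{(N1)}$. We shrink $I'$ so that they hold everywhere.

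The extensions $\tau_*$ over $I'$ form a non-empty torsor under the sections of a vector bundle on an affine scheme. Restriction of these sections to the given fiber is surjective. Hence the extensions chosen in Lemma \ref{second} extend over $I'$. The coefficients of $B$ then vary algebraically, and $\mathbf{(N4)}$ holds after shrinking $I'$ again.

By $\mathbf{(N1)}$, the map $I'\to|\CO_{\p^4}(5)|$ has finite fibers. It is therefore dominant, and its image contains a non-empty open set $U$. \qed
\\

Theorem \ref{thmA} follows from Theorems \ref{main} and \ref{quintic}, with $d_0=5N_0$ and $d_1=5N_1$.

\begin{rmk}\label{upper}
On any quintic, five-tuples of binary forms of degree $d$ which satisfy $F=0$ form a subscheme of $\p^{5d+4}$ cut out by equations of degree $5$. The parametrisations of a rigid rational curve of degree $d$ are dense in one of its irreducible components. By the refined B\'ezout theorem \cite[Example 12.3.1]{Fu}, there are at most $5^{5d+4}$ such curves. For $X\in U(\BC)$, the logarithm of the number of rigid rational curves of degree at most $d$ is therefore bounded above and below by positive multiples of $d$, for $d\gg0$.
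\end{rmk}

\begin{thebibliography}{CdOGP}

\bibitem[AO]{AO} D. Abramovich and F. Oort, \textit{Stable maps and Hurwitz schemes in mixed characteristics}, Contemp. Math. \textbf{276} (2001).

\bibitem[BHT]{BHT} F. Bogomolov, B. Hassett and Y. Tschinkel, \textit{Constructing rational curves on K3 surfaces}, Duke Math. J. \textbf{157} (2011), arXiv:0907.3527.

\bibitem[BKL]{BKL} J. Bryan, S. Katz and N. C. Leung, \textit{Multiple covers and the integrality conjecture for rational curves in Calabi--Yau threefolds}, J. Algebraic Geom. \textbf{10} (2001), arXiv:math/9911056.

\bibitem[Ca]{Ca} J. W. S. Cassels, \textit{An embedding theorem for fields}, Bull. Austral. Math. Soc. \textbf{14} (1976).

\bibitem[CdOGP]{CdOGP} P. Candelas, X. de la Ossa, P. Green and L. Parkes, \textit{A pair of Calabi--Yau manifolds as an exactly soluble superconformal theory}, Nuclear Phys. B \textbf{359} (1991).

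\bibitem[CGL]{CGL} X. Chen, F. Gounelas and C. Liedtke, \textit{Curves on K3 surfaces}, Duke Math. J. \textbf{171} (2022).

\bibitem[CK]{CK} D. Cox and S. Katz, \textit{Mirror symmetry and algebraic geometry}, Amer. Math. Soc., 1999.

\bibitem[Cl]{Cl} H. Clemens, \textit{Homological equivalence, modulo algebraic equivalence, is not finitely generated}, Publ. Math. IH\'ES \textbf{58} (1983).

\bibitem[Fu]{Fu} W. Fulton, \textit{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Il]{Il} L. Illusie, \textit{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. \textbf{239}, Springer, 1971.

\bibitem[Ka]{Ka} S. Katz, \textit{On the finiteness of rational curves on quintic threefolds}, Compositio Math. \textbf{60} (1986).

\bibitem[Kl]{Kl} H. Kley, \textit{Rigid curves in complete intersection Calabi--Yau threefolds}, Compositio Math. \textbf{123} (2000).

\bibitem[Kn]{Kn} A. L. Knutsen, \textit{On isolated smooth curves in general complete intersection Calabi--Yau threefolds}, Trans. Amer. Math. Soc. \textbf{364} (2012).

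\bibitem[KP]{KP} S. Kleiman and R. Piene, \textit{Node polynomials for families: results and examples}, arXiv:math/0111299.

\bibitem[LL]{LL} J. Li and C. Liedtke, \textit{Rational curves on K3 surfaces}, Invent. Math. \textbf{188} (2012), arXiv:1012.3777.

\bibitem[Nes]{Nes} D. Nesterov, \textit{Quasimaps to moduli spaces of sheaves}, arXiv preprint (2021).

\bibitem[SGA1]{SGA} A. Grothendieck, \textit{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. \textbf{224}, Springer, 1971.

\bibitem[Va]{Va} I. Vainsencher, \textit{Enumeration of $n$-fold tangent hyperplanes to a surface}, J. Algebraic Geom. \textbf{4} (1995), arXiv:alg-geom/9312012.

\bibitem[Za]{Za} A. Zahariuc, \textit{Deformation of quintic threefolds to the chordal variety}, Trans. Amer. Math. Soc. \textbf{370} (2018).

\end{thebibliography}
\end{document}
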